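\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,thm-restate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\NP}{\mathsf{NP}}

\begin{document}
\title[Correction terms and computational complexity]{Heegaard Floer correction terms and computational complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the computational complexity of the Heegaard Floer correction term of $-1$-surgery on a knot: comparing it with a given integer is $\PSPACE$-complete. In particular, the correction term of a triangulated homology sphere is $\PSPACE$-hard even to approximate. We also prove that it is $\NP$-hard to decide whether a homology sphere is trivial in the homology cobordism group, or embeds smoothly in the four-sphere. The proofs develop an idea of Afton, Kuzbary and Lidman: up to an error independent of the surgery coefficients, the correction term of a surgery depends on the link only through its linking numbers.
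\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Recall that every integral homology $3$-sphere bounds a contractible topological $4$-manifold \cite{Freedman}, while many bound no smooth homology ball. Which ones do, and which ones embed smoothly in $S^4$, are long-standing questions \cite[Problems 3.20 and 4.2]{Kirby}. One of the main tools for studying them is the correction term, or $d$-invariant, of Ozsv\'ath and Szab\'o \cite{OS}. This is an even integer $d(Y)$ which adds under connected sum, changes sign with the orientation, and vanishes if $Y$ bounds a smooth rational homology ball. In this paper we ask how hard it is to compute.

We first summarize what is known. There are formulas for $d$ in special families, such as negative-definite plumbed manifolds (see \cite{Khan} and the references there) and surgeries on two-component L-space links \cite{GLM,Li}. Grid diagrams give algorithms in general \cite{MOS,MOT}, but they involve chain complexes of exponential size. Khovanov homology is known to be hard to compute because its Euler characteristic is \cite{JVW}; see \cite{KS} for recent work. That argument is not available here, since the Alexander polynomial of a knot, and with it the Casson invariant of a surgery on the knot, can be computed in polynomial time. On the four-dimensional side, de Mesmay, Rieck, Sedgwick and Tancer \cite{MRST} proved that the four-ball Euler characteristic of a link is $\NP$-hard. We know of no hardness result in the literature for the $d$-invariant or for homology cobordism.

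Our main result identifies the complexity of $d$ for surgeries on knots. Here $\PSPACE$ is the class of problems that can be solved with polynomial memory.

\begin{restatable}{thm}{mainthm}\label{thm:main}
The following problem is $\PSPACE$-complete: given a diagram of a knot $K\subset S^3$ and an integer $R$, decide whether $d(S^3_{-1}(K))\geq R$.
\end{restatable}

By \cite[Proposition 1.6]{NiWu} we have $d(S^3_{-1}(K))=2V_0(\overline K)$, where $\overline K$ is the mirror image, so the theorem also determines the complexity of the concordance invariant $V_0$. Additivity turns it into a statement about approximation.

\begin{cor}\label{cor:approx}
Fix $0<\epsilon<1$. Given an oriented homology sphere $Y$ triangulated with $t$ tetrahedra, it is $\PSPACE$-hard to distinguish $d(Y)\geq t^{1-\epsilon}$ from $d(Y)\leq -t^{1-\epsilon}$.
\end{cor}
\begin{proof}
Since $0\leq V_0\leq g(K)$, we may assume in Theorem~\ref{thm:main} that $R$ is even, positive, and at most twice the number of crossings. Let $Y'$ be the connected sum of two copies of $S^3_{-1}(K)$ and $R-1$ copies of the Poincar\'e sphere, oriented so that $d=-2$. Then $d(Y')\geq2$ if the answer is yes, and $d(Y')\leq-2$ otherwise. The sum of $u$ copies of $Y'$ can be triangulated with at most $ut_0$ tetrahedra, where $t_0$ is polynomial in the input. Take $u=t_0^{\lceil 1/\epsilon\rceil}$.
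\end{proof}

An obstruction can be hard to compute without the underlying geometric problem being hard. Our second theorem addresses the geometric problems directly.

\begin{restatable}{thm}{cobordism}\label{thm:cobordism}
From a $3$-CNF formula $\Phi$ one can construct in polynomial time a triangulated homology sphere $Y_\Phi$ with the following properties.
\begin{enumerate}
\item If $\Phi$ is satisfiable, then $Y_\Phi$ bounds a smooth contractible $4$-manifold whose double is diffeomorphic to $S^4$.
\item If $\Phi$ is not satisfiable, then $d(Y_\Phi)>0$.
\end{enumerate}
Consequently, it is $\NP$-hard to decide whether a homology sphere smoothly bounds a contractible manifold, an integral homology ball, or a rational homology ball, and whether it embeds smoothly in $S^4$.
\end{restatable}

Both theorems grow out of the work of Afton, Kuzbary and Lidman \cite{AKL} on the Torelli group. Building on \cite{LMP}, they show that each generator of that group changes $d$ by a bounded amount. They deduce that if two links have the same linking numbers, then the $d$-invariants of corresponding homology sphere surgeries differ by a constant \emph{independent of the surgery coefficients} \cite[Lemma 4.1]{AKL}. By recording powers of Dehn twists as framings on meridians, and comparing with a link whose surgeries are all $S^3$, they prove that $d$ is bounded on many families of Torelli surgeries.

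We apply the same idea to families on which $d$ grows. When the number of twists is large the bounded error is negligible, so it should be possible to program $d$ through linking numbers alone. For this we need an error that is polynomial in the size of the link. We also need something to compare with, since we have no model link for a general linking matrix. In Theorem~\ref{thm:lattice} we compare with the lattice itself. As a result, after $n_j$ twists along circles with linking vectors $w_j$, the $d$-invariant is estimated by a min-max of the function
\[
(\text{a quadratic function of }\theta)+\sum_j n_j\,\beta(w_j\cdot\theta),
\]
where $\beta(t)=\{t\}(1-\{t\})$ and $\{t\}$ is the fractional part. If the quadratic part has one positive direction, this min-max is the height of a mountain pass. Finding a pass in high dimensions is a reconfiguration problem, and this is the source of $\PSPACE$-hardness.

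\begin{rmk}
The weighted cubes in our proof are those of N\'emethi's lattice homology \cite{Nemethi}. For plumbing trees, Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS} related them to the link surgery formula, and Zemke \cite{ZemkeLattice} proved that they compute Heegaard Floer homology exactly. Theorem~\ref{thm:lattice} is an approximate counterpart for arbitrary links. In Theorem~\ref{thm:cobordism}, the use of Hopf links for variables and of a Brunnian configuration for each clause follows \cite{MRST}.
\end{rmk}

\begin{rmk}
We prove membership in $\PSPACE$ only for surgeries on knots. We give no upper bound for the problems in Theorem~\ref{thm:cobordism}.
\end{rmk}

\subsection{Outline}
Section~\ref{sec:background} collects the results we quote. Section~\ref{sec:asymptotic} proves the estimates for $d$. In Section~\ref{sec:families} we construct the hard families and prove Theorem~\ref{thm:cobordism}. In Section~\ref{sec:knots} we pass to knots and prove Theorem~\ref{thm:main}.

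\section{Background}\label{sec:background}
Since the argument draws on complexity theory, Kirby calculus and Floer homology, we review what is needed from each. Homology has coefficients in $\F=\Z/2$. The \emph{size} of a link diagram is its number of crossings plus its number of components; framings do not count. Constants implicit in $O(\cdot)$ are universal. We write $\|t\|$ for the distance from $t\in\R$ to $\Z$. The function $\beta$ is even, $1$-periodic and $1$-Lipschitz, and
\begin{equation}\label{eq:fourier}
\beta(t)=\frac16-\sum_{k\geq1}\frac{\cos 2\pi kt}{\pi^2k^2}.
\end{equation}

\subsection{Decision problems}
Besides the $\NP$-hardness of $3$-SAT, we use the following problem. Fix a graph and an integer $k\geq1$. Call two independent sets of vertices \emph{$k$-equivalent} if they are joined by a sequence of independent sets, all of size at least $k$, in which each step adds or removes one vertex. Nested independent sets of size at least $k$ are $k$-equivalent.

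\begin{thm}[\cite{Ito}, building on \cite{HD}]\label{thm:reconfiguration}
Given a graph, an integer $k\geq1$, and independent sets $A,B$ of size at least $k$, it is $\PSPACE$-complete to decide whether $A$ and $B$ are $k$-equivalent.
\end{thm}

\subsection{Twisting a framed link}
Let $L_0$ be an oriented framed link with linking matrix $\Lambda_0$. Let $c_j$ be finitely many circles in its complement which bound mutually disjoint disks, and let $w_j$ be the vector of linking numbers of $c_j$ with the components of $L_0$. Insert $n_j$ right-handed full twists in the framed strands through the $j$th disk. The linking matrix becomes $\Lambda_0+\sum n_jw_jw_j^T$.

\begin{dfn}
The twisting is \emph{balanced} if every $n_j$ is even and $\sum_j n_jw_jw_j^T=0$.
\end{dfn}

The twists are produced by $-1/n_j$-surgery on $c_j$. By a slam dunk, surgery on the twisted link is therefore also surgery on
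\begin{equation}\label{eq:earrings}
L=L_0\cup\bigcup_j(c_j\cup e_j),
\end{equation}
where $c_j$ has framing $0$ and $e_j$ is a meridian of $c_j$ with framing $n_j$. As in \cite[Section 4.2]{AKL}, the point is that the underlying link does not depend on the $n_j$.

\subsection{The link surgery formula}
We grade $HF^-(S^3)=\F[U]$ so that $1$ has degree $0$. Then $d(Y)$ is the largest degree of an element of $HF^-(Y)$ which is not killed by a power of $U$.

Let $L=L_1\cup\dots\cup L_\ell\subset S^3$ be an oriented framed link whose linking matrix $\Lambda$ is unimodular. Choose a characteristic vector $\kappa\in\Z^\ell$, so that $(\Lambda\kappa)_i\equiv\Lambda_{ii}\pmod2$, and put
\begin{equation}\label{eq:q}
q(x)=(x+\kappa/2)^T\Lambda\,(x+\kappa/2),\qquad x\in\R^\ell.
\end{equation}
For $I\subset\{1,\dots,\ell\}$, let $L_I$ be the corresponding sublink and $\mathbf 1_I$ the indicator vector, and write $\mathbf 1=(1,\dots,1)$. A \emph{cube} is a set $\sigma=x+[0,1]^I$ with $x\in\Z^\ell$. To it we associate the numbers
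\[
s=\Lambda\Big(x+\frac{\kappa+\mathbf 1}2\Big),\qquad s_i'=s_i-\frac12\lk(L_i,L-L_I)\quad(i\in I).
\]
The link surgery complex is usually indexed by the pairs $(s,L_I)$. Since $\Lambda$ is unimodular, these correspond bijectively to cubes.

\begin{thm}[{\cite[Theorem 1.1]{MO}; for the grading, \cite[Section 10]{Zemke}}]\label{thm:MO}
There is a graded complex $(C,D)$ over $\F[U_1,\dots,U_\ell]$, equal in each degree to a product $\prod_\sigma C_\sigma$ over all cubes, whose homology is $HF^-(S^3_\Lambda(L))$ as an absolutely graded module over $\F[U]$, where $U=U_1$. For $\sigma=x+[0,1]^I$ it has the following properties.
\begin{enumerate}
\item There is a Heegaard diagram for $L_I$, with basepoints $w_1,\dots,w_\ell$ and $z_i$ for $i\in I$, such that $C_\sigma$ is the subcomplex of the $\mathbf w$-pointed complex $CF^-$ freely generated by the elements
\[
\prod_{i\in I}U_i^{\max(A_i(\mathbf y)-s_i',\,0)}\cdot\mathbf y .
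\]
Here $\mathbf y$ runs over the intersection points and the $A_i$ are the Alexander gradings.
\item The grading on $C_\sigma$ is $\gr_{\mathbf w}+q(x)+|I|-\frac14(2\ell+3\operatorname{sign}\Lambda)$.
\item $D$ maps $C_\sigma$ into the sum of the $C_\tau$ over the faces $\tau$ of $\sigma$. The component with $\tau=\sigma$ is the differential of $C_\sigma$. The component to a facet in direction $i$ is a chain map which multiplies each generator by a power of $U_i$, followed by a homotopy equivalence.
\end{enumerate}
\end{thm}

As usual for Floer complexes with several basepoints, all the $U_i$ act in the same way on $H_*(C_\sigma)$. Hence $H_*(C_\sigma)$ is finitely generated over $\F[U]$, and the maps to facets become quasi-isomorphisms after inverting $U$. If $\sigma$ is a vertex, then $H_*(C_\sigma)\cong\F[U]$.

\section{Proofs of the asymptotic estimates}\label{sec:asymptotic}
In this section we bound $d$ in terms of the linking matrix. Keep the notation above, suppose that $L$ has a diagram of size $m$, and define
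\[
Q(x)=q(x)+\sum_i\Lambda_{ii}\,\beta(x_i).
\]
This function agrees with $q$ on $\Z^\ell$, and on each cube it is affine in each variable separately.

\begin{dfn}
A \emph{spanning cycle} for $\Lambda$ is a continuous map $\gamma\colon\Gamma\to\R^\ell$ from a manifold without boundary with the following property. There is a subspace $\Pi$ on which $\Lambda$ is negative definite, with quotient map $p\colon\R^\ell\to\R^\ell/\Pi$, such that $\dim\Gamma=\dim\R^\ell/\Pi$ and $p\circ\gamma$ is proper and of odd degree.
\end{dfn}

\begin{thm}\label{thm:lattice}
If $Q\geq a$ on the image of a spanning cycle for $\Lambda$, then
\[
d(S^3_\Lambda(L))\geq a-O(m^2).
\]
\end{thm}

The error term does not involve the framings. To prove the theorem we locate the generators belonging to one cube, compute homology after inverting $U$, and then turn a spanning cycle into a Floer cycle.

\subsection{A single cube}
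Let $\mu(\sigma)$ be the minimum of $q$ over the vertices of $\sigma$.

\begin{lem}\label{lem:window}
There is $E=O(m^2)$ such that, for every cube $\sigma$, the finite-dimensional space $H_*(C_\sigma/U)$ is supported in degrees within $E$ of $\mu(\sigma)$.
\end{lem}
\begin{proof}
Divide $C_\sigma/U_1$ successively by $U_2,\dots,U_\ell$. By the long exact sequence, each step preserves the top degree of the homology and lowers the bottom degree by one. It therefore suffices to treat $C_\sigma/(U_1,\dots,U_\ell)$.

A disk $\phi$ from $\mathbf y$ to $\mathbf y'$ which contributes to this quotient has $n_{w_i}(\phi)=0$ for $i\notin I$. For $i\in I$ it satisfies
\[
n_{w_i}(\phi)=\max(A_i(\mathbf y')-s_i',0)-\max(A_i(\mathbf y)-s_i',0).
\]
Since $A_i(\mathbf y)-A_i(\mathbf y')=n_{z_i}(\phi)-n_{w_i}(\phi)$, this gives
\[
n_{w_i}(\phi)+n_{z_i}(\phi)=|A_i(\mathbf y')-s_i'|-|A_i(\mathbf y)-s_i'|.
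\]
Thus $\sum_{i\in I}|A_i-s_i'|$ defines a filtration whose associated graded complex counts the disks missing all basepoints. Its homology is $\widehat{HFL}(L_I)$ tensored with at most $\ell$ copies of $\F_{0}\oplus\F_{-1}$, which come from the extra basepoints. (For $I=\emptyset$, read $\widehat{HF}(S^3)$.)

The link $L_I$ has a grid diagram with $O(m)$ rows \cite{BP}. The grading formulas for grid diagrams \cite{MOST} count pairs of points in the grid, so $|\gr_{\mathbf w}|$ and $\sum_i|A_i|$ are $O(m^2)$ on the support of this homology. By parts (1) and (2) of Theorem~\ref{thm:MO}, all the degrees in question equal
\[
q(x)+\sum_{i\in I}\min(2s_i',0)+O(m^2).
\]
On the other hand, expanding \eqref{eq:q} gives, for $J\subset I$,
\[
q(x+\mathbf 1_J)=q(x)+\sum_{i\in J}2s_i'-\lk(L_J,L_{I-J}).
\]
The last term is at most $m$ in absolute value. Minimizing over $J$ finishes the proof.
\end{proof}

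As a graded complex over $\F[U]$, each $C_\sigma$ is free and bounded above. It is therefore the direct sum of a contractible complex and a complex $M_\sigma$ with underlying module $H_*(C_\sigma/U)\otimes\F[U]$. We apply the homological perturbation lemma, treating the components of $D$ which lower the dimension of a cube as the perturbation. The resulting series are finite and only pass from cubes to their faces, so they make sense on the product. We obtain a complex $M=\prod_\sigma M_\sigma$ homotopy equivalent to $C$. Its differential, still denoted $D$, maps each cube into its faces, and the components to facets are still quasi-isomorphisms after inverting $U$.

\subsection{Inverting $U$}
Let $\mathcal R=\F[U,U^{-1}]$. For a union of cubes $X\subset\R^\ell$, let $M^\infty(X)$ be the complex which in each degree is $\prod_{\sigma\subset X}U^{-1}M_\sigma$. The link surgery complex with $U$ inverted was studied by Lidman \cite{Lidman}, who showed that triple linking numbers appear in its higher differentials. In our setting these have no effect, because $\R^\ell$ is contractible. We write $H^{\mathrm{lf}}_*$ for locally finite homology.

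\begin{lem}\label{lem:infinity}
Up to an overall shift in degree, there are isomorphisms
\[
H_*(M^\infty(X))\cong H^{\mathrm{lf}}_*(X)\otimes\mathcal R
\]
of graded $\mathcal R$-modules which commute with inclusions $X\subset X'$.
\end{lem}
\begin{proof}
Write a cube as $\sigma=\sigma'\times[0,1]$. Its faces not contained in $\sigma'\times\{0\}$ come in pairs $\tau\times[0,1]$, $\tau\times\{1\}$. Filtering by $\dim\tau$, we see that $M^\infty(\sigma)/M^\infty(\sigma'\times\{0\})$ is built from cones of quasi-isomorphisms, and so is acyclic. The same applies to the opposite facet. Hence $H_*(M^\infty(\sigma))\cong\mathcal R$ for every cube, and inclusions of faces induce isomorphisms. Shift degrees so that these groups are $\F$ in even degrees and zero in odd degrees.

We construct elements $\iota(\sigma)\in M^\infty(\sigma)$ of degree $\dim\sigma$ with $D\iota(\sigma)=\iota(\partial\sigma)$. For a vertex, take a cycle representing the nonzero class in degree $0$. Suppose that $\iota$ is defined in dimensions less than $k$. For a $k$-cube $\sigma$, the obstruction to defining $\iota(\sigma)$ is
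\[
o(\sigma)=[\iota(\partial\sigma)]\in H_{k-1}(M^\infty(\sigma)).
\]
It vanishes for even $k$, and for $k=1$ it is $1+1=0$. For odd $k\geq3$, we may regard $o$ as a cellular cochain on $\R^\ell$ with values in $\F$. It is a cocycle because $\partial^2=0$, and so $o=\delta o'$ for some $o'$. For each $(k-1)$-cube $\tau$ with $o'(\tau)=1$, add to $\iota(\tau)$ a cycle generating $H_{k-1}(M^\infty(\tau))$. This preserves the equations already established and makes $o$ vanish, so the induction continues.

On the cellular chains of a cube, tensored with $\mathcal R$, the map $\iota$ is a quasi-isomorphism, as one checks at a vertex. By induction on dimension and the five lemma, the induced map $\mathcal R\cdot\sigma\to U^{-1}M_\sigma$ is a quasi-isomorphism for each $\sigma$. Finally, $\iota$ extends to locally finite chains on any $X$. It is a quasi-isomorphism there, because the filtration by skeleta is finite and products are exact.
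\end{proof}

\subsection{From spanning cycles to Floer cycles}
Let $X_a$ be the union of the cubes with $\mu(\sigma)\geq a$. Then $Q\geq a$ on $X_a$. The next lemma is an approximate converse, which holds however steep $Q$ may be.

\begin{lem}\label{lem:round}
There is a continuous map $\rho\colon\R^\ell\to\R^\ell$ which takes each cube into itself and takes $\{Q\geq a\}$ into $X_{a-m}$ for every $a$.
\end{lem}
\begin{proof}
If $x_i\in\Z$, set $\rho(x)_i=x_i$. Otherwise let $t=\{x_i\}$ and $\lambda_i=\partial_iQ(x)$, and set
\[
\rho(x)_i=\begin{cases}
\lfloor x_i\rfloor+\min\big(1,\ \max(1,\lambda_i)\,t\big)&\text{if }\lambda_i\geq0,\\
\lceil x_i\rceil-\min\big(1,\ \max(1,-\lambda_i)(1-t)\big)&\text{if }\lambda_i\leq0.
\end{cases}
\]
This is continuous, since $\lambda_i$ is continuous where $x_i\notin\Z$ and is bounded on bounded sets.

Let $v$ be a vertex of the smallest cube containing $\rho(x)$. We claim that $\lambda_i(v_i-x_i)\geq-1$ whenever $x_i\notin\Z$. Indeed, if $\lambda_i\geq0$ and $v_i<x_i$, then $\rho(x)_i<\lceil x_i\rceil$, and so $\lambda_it<1$. The other case is symmetric. Now
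\[
q(v)=Q(x)+\sum_{x_i\notin\Z}\lambda_i(v_i-x_i)+\sum_{i\neq j}\Lambda_{ij}(v_i-x_i)(v_j-x_j).
\]
As $\sum_{i\ne j}|\Lambda_{ij}|$ is at most the number of crossings, $q(v)\geq Q(x)-m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Let $\gamma$, $\Pi$ and $p$ be as in the definition of a spanning cycle, and put $b=a-m$. Since $Q-q$ is bounded and $\Pi$ is negative definite, $p$ is proper on every $X_{b'}$. By Lemma~\ref{lem:round}, $\rho\circ\gamma$ takes values in $X_b$. The map $p\circ\rho\circ\gamma$ is at bounded distance from $p\circ\gamma$, so it too is proper and of odd degree. Therefore
\[
\alpha=(\rho\circ\gamma)_*[\Gamma]\in H^{\mathrm{lf}}_*(X_b)
\]
is defined, and $p_*$ shows that its image in $H^{\mathrm{lf}}_*(X_{b'})$ is nonzero for all $b'\leq b$.

Comparing degrees by means of Lemma~\ref{lem:window} gives, in every degree $j$,
\begin{equation}\label{eq:sandwich}
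M^\infty(X_{j+E})_j\ \subset\ M_j\ \subset\ M^\infty(X_{j-E})_j.
\end{equation}
By Lemma~\ref{lem:infinity}, there is $k\in\Z$ such that $\alpha\otimes U^k$ is represented by a cycle $\xi\in M^\infty(X_b)$ of some degree $j$ with $b-E-2<j\leq b-E$. By the first inclusion, $\xi$ lies in $M$. If some $U^r\xi$ were a boundary in $M$, then by the second inclusion it would be a boundary in $M^\infty(X_{b'})$ for some $b'\leq b$. This contradicts the previous paragraph. Hence $d(S^3_\Lambda(L))\geq j>a-m-E-2$.
\end{proof}

\subsection{Balanced twisting}
We now state the estimate in the form in which we will use it. Let $L_0$ have framings in $\{0,\pm1\}$ and unimodular linking matrix $\Lambda_0$. Let $q_0(\theta)$ be the function \eqref{eq:q} for $\Lambda_0$ and a characteristic vector $\kappa_0$. Given a balanced twisting, let $Y$ be the homology sphere obtained by surgery on the twisted link, and put
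\[
G(\theta)=q_0(\theta)+\sum_jn_j\,\beta(w_j\cdot\theta).
\]

\begin{prop}\label{prop:twist}
There is a universal integer $C_0$ with the following property. Suppose that $L_0\cup\bigcup_jc_j$ has a diagram of size $m$.
\begin{enumerate}
\item If $G\geq a$ on a spanning cycle for $\Lambda_0$, then $d(Y)\geq a-C_0m^2$.
\item If $G\leq a$ on a spanning cycle for $-\Lambda_0$, then $d(Y)\leq a+C_0m^2$.
\end{enumerate}
\end{prop}
\begin{proof}
Mirroring negates $\Lambda_0$, $G$ and $d$, so it is enough to prove (1). We apply Theorem~\ref{thm:lattice} to the link \eqref{eq:earrings}, which has size $O(m)$. Let $u_j$ and $z_j$ be the coordinates belonging to $c_j$ and $e_j$. The linking matrix defines the quadratic form
\[
\theta^T\Lambda_0\theta+\sum_j\big(2u_j(z_j+w_j\cdot\theta)+n_jz_j^2\big).
\]
Make the integrally invertible substitution
\[
\zeta_j=z_j+w_j\cdot\theta,\qquad v_j=u_j+\tfrac12n_j(\zeta_j-2w_j\cdot\theta).
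\]
Since the twisting is balanced, the form becomes $\theta^T\Lambda_0\theta+2\sum\zeta_jv_j$. The vector with $(\theta,\zeta,v)=(\kappa_0,0,0)$ is characteristic, and with this choice
\[
Q=q_0(\theta)+\sum_i(\Lambda_0)_{ii}\,\beta(\theta_i)+\sum_j\big(2\zeta_jv_j+n_j\,\beta(\zeta_j-w_j\cdot\theta)\big).
\]

For $y_j\in\R$, let $v_j$ be the point of $[-|n_j|/2,|n_j|/2]$ nearest to $y_j$, and let $\zeta_j=y_j-v_j$. Along this curve $2\zeta_jv_j=|n_j\zeta_j|$. As $\beta$ is even and $1$-Lipschitz, the $j$th term of the last sum is then at least $n_j\beta(w_j\cdot\theta)$. Hence $Q\geq a-m$ on the product of the given cycle with all these curves.

Let $\Pi_0$ be the negative-definite subspace for the given cycle. The subspace $\{\theta\in\Pi_0,\ \zeta+v=0\}$ is negative definite. Since $\zeta_j+v_j=y_j$, the projection of the product to the quotient is the original projection times an identity map. So the product is a spanning cycle, and Theorem~\ref{thm:lattice} applies.
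\end{proof}

\begin{ex}
A circle with $w_j=0$ contributes nothing to $G$, and neither does a pair with equal linking vectors and opposite twisting. This is the situation for the separating twists and bounding pair maps of \cite[Section 4]{AKL}, where $d$ stays bounded. For an example with growth, take a $+1$-framed unknot, twist two parallel strands $N$ times, and twist a single strand $-4N$ times, where $N>0$ is even. This gives $S^3_1(T_{2,2N+1})$, and
\[
G(\theta)=(\theta+\tfrac12)^2+N\beta(2\theta)-4N\beta(\theta)=(\theta+\tfrac12)^2-2N\|\theta\|.
\]
The real line is a spanning cycle for $\Lambda_0$, and the point $-\frac12$ is one for $-\Lambda_0$. We obtain $d=-N+O(1)$, in agreement with the known value $-N$.
\end{ex}

\section{Families of homology spheres with hard $d$-invariants}\label{sec:families}
We first construct a balanced twisting which detects whether several coordinates are all far from $\Z$. As a warm-up we use it to encode satisfiability, and then we turn to reconfiguration.

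\subsection{Brunnian braids}
Let $r\in\{2,3\}$. Consider a disk with $2r$ small holes at the vertices of a regular polygon, numbered in cyclic order. Its mapping class group is the group of framed pure braids on $2r$ strands. For $S\subset\{1,\dots,2r\}$, let $D_S$ be a thin neighborhood of the convex hull of the holes in $S$. Let $\pi_S$ be the endomorphism which forgets the strands outside $S$ and performs the remaining braid inside $D_S$. Then $\pi_S\pi_{S'}=\pi_{S\cap S'}$. If $\Delta$ is the right-handed full twist, then $\Delta_S=\pi_S(\Delta)$ is the full twist along $\partial D_S$.

Write $\pi^i$ for the endomorphism which forgets only the $i$th strand. We use a standard recursion for Brunnian braids (compare \cite{Stanford}). For an even integer $n$, set
\[
\psi_0=\Delta^{-n},\qquad\psi_i=\psi_{i-1}\cdot\pi^i(\psi_{i-1})^{-1},\qquad\psi(n)=\psi_{2r}.
\]
The $\pi^i$ are commuting idempotents, so induction gives $\pi^j(\psi_i)=1$ for $j\leq i$. Thus \emph{deleting any strand makes $\psi(n)$ trivial as a framed braid}. In particular its linking numbers and framings vanish. Expanding the recursion writes $\psi(n)$ as a product of the twists $\Delta_S^{\epsilon_Sn}$, where $\epsilon_S=(-1)^{|S|+1}$. There is one factor for each $S$, in an order independent of $n$.

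Let $L_0$ be a framed link, with one coordinate of $\theta$ for each component. Let $t_1,\dots,t_r$ be linear forms in $\theta$ with nonnegative integer coefficients. Choose a cylinder over our disk, away from $L_0$. For each $i$, push thin fingers out of the components of $L_0$ and through the cylinder, taking as many from each component as its coefficient in $t_i$. Arrange that each of these fingers has one side running up through hole $2i-1$ and the other running down through hole $2i$. So far this is an isotopy of $L_0$. Now insert $\psi(n)$ in the cylinder. We call this \emph{placing $\psi(n)$ on $(t_1,\dots,t_r)$}. In the language of \cite{AKL}, it is a Torelli surgery along the boundary of a handlebody of genus $2r$.

\begin{lem}\label{lem:gadget}
Placing $\psi(n)$ on $(t_1,\dots,t_r)$ is a balanced twisting along at most $64$ circles which do not depend on $n$. It contributes $nf(t_1,\dots,t_r)$ to $G$, where
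\[
f(t_1,\dots,t_r)=\sum_{k\geq1}\frac1{\pi^2k^2}\prod_{i=1}^r4\sin^2(\pi kt_i).
\]
The function $f$ is nonnegative and vanishes if some $t_i\in\Z$. Moreover,
\begin{equation}\label{eq:f}
f(t_1,t_2)=4\min(\|t_1\|,\|t_2\|),\qquad f(t_1,t_2,t_3)\geq\prod_{i=1}^3(2\|t_i\|)^2.
\end{equation}
\end{lem}
\begin{proof}
The circles are the curves $\partial D_S$, placed at distinct heights. Put $(x_1,\dots,x_{2r})=(t_1,-t_1,\dots,t_r,-t_r)$. For the circle $\partial D_S$ we have $w\cdot\theta=x_S$, where $x_S=\sum_{i\in S}x_i$. The sum $\sum_S\epsilon_Sx_S^2$ vanishes, being a finite difference of order $2r>2$ of a quadratic function. So the twisting is balanced. The formula for $f=\sum_S\epsilon_S\beta(x_S)$ follows from \eqref{eq:fourier} and
\[
\sum_S(-1)^{|S|}e^{2\pi\mathrm ikx_S}=\prod_{i=1}^r|1-e^{2\pi\mathrm ikt_i}|^2 .
\]
If $r=2$ and $0\leq t_2\leq t_1\leq\frac12$, then
\[
f=4\beta(t_1)+4\beta(t_2)-2\beta(t_1+t_2)-2\beta(t_1-t_2)=4t_2,
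\]
and the remaining cases follow by symmetry. If $r=3$, keep only the term $k=1$ and use $|\sin\pi t|\geq2\|t\|$.
\end{proof}

\subsection{Satisfiability}

\cobordism*

\begin{proof}
Suppose that $\Phi$ has $n$ variables. Let $L_0$ be a split union of $n$ positive Hopf links with all framings zero, and label the components of each by a variable $x$ and its negation $\bar x$. For each clause $\alpha_1\vee\alpha_2\vee\alpha_3$, place $\psi(N)$ on $(\theta_{\alpha_1},\theta_{\alpha_2},\theta_{\alpha_3})$, using disjoint cylinders. Let $Y_\Phi$ be surgery on the resulting link. Together with the twisting circles, $L_0$ has a diagram whose size $m$ is polynomial in the length of $\Phi$ and independent of $N$. Take $N=64(C_0m^2+n)$. Then the twisted diagram, and from it a triangulation of $Y_\Phi$, can be produced in polynomial time.

Suppose that $\Phi$ is satisfiable, and fix a satisfying assignment. In each cylinder at most four strands belong to false literals. By the Brunnian property we may straighten these strands, so the false components form a $0$-framed unlink. Regard them as dotted circles. This gives a $4$-manifold $W$ with $n$ one-handles, $n$ two-handles, and boundary $Y_\Phi$.

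In each cylinder, the false strands together with any one true strand still form a trivial braid. Hence each true strand is homotopic to a straight one, relative to its endpoints, in the complement of the false strands. It follows that each attaching circle is homotopic to a meridian of the dotted circle with the opposite label. We finish with the argument of Mazur \cite{Mazur}. The two-handles of $W\times[0,1]$ are attached along circles in $\#^nS^1\times S^3$, where homotopy implies isotopy, so they cancel the one-handles. Thus $W\times[0,1]\cong B^5$, which proves (1).

Now suppose that $\Phi$ is not satisfiable. Take $\kappa_0=0$, so that $q_0=2\sum_x\theta_x\theta_{\bar x}$. The affine subspace
\[
\Gamma=\{\theta_x-\theta_{\bar x}=\tfrac12\text{ for all }x\}
\]
is a spanning cycle, with $\Pi=\{\theta_x+\theta_{\bar x}=0\text{ for all }x\}$, and $q_0\geq-n/8$ on it. At any point of $\Gamma$, each variable has a literal $\alpha$ with $\|\theta_\alpha\|\geq\frac14$. Declare one such literal false for each variable. Some clause then has three false literals, and by \eqref{eq:f} it contributes at least $N/64$ to $G$. The contributions of the other clauses are nonnegative. By Proposition~\ref{prop:twist},
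\[
d(Y_\Phi)\geq N/64-n/8-C_0m^2>0.
\]

Each property in the last sentence of the theorem holds in case (1). Each fails in case (2), since a homology sphere in $S^4$ separates it into two homology balls.
\end{proof}

\subsection{Reconfiguration}\label{sec:reconfiguration}
Fix an instance $(\mathcal G,k,A,B)$ of the problem in Theorem~\ref{thm:reconfiguration}, with vertex set $V$ of size $n$. Form a graph $\mathcal G^+$ by adding a vertex $a$ joined to every vertex of $V-A$, and a vertex $b$ joined to every vertex of $V-B$.

Let $L_0$ be an unlink with $n+3$ components, whose coordinates are $\theta_+$, $\theta_-$, $\theta_0$, and $\theta_v$ for $v\in V$. The first component has framing $+1$ and the others have framing $-1$. With $\kappa_0=\mathbf 1$,
\[
q_0=(\theta_++\tfrac12)^2-(\theta_-+\tfrac12)^2-(\theta_0+\tfrac12)^2-\sum_{v\in V}(\theta_v+\tfrac12)^2.
\]
Assign a linear form to each vertex of $\mathcal G^+$ by
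\[
t_a=\theta_+,\qquad t_b=2\theta_++\theta_-,\qquad t_v=\theta_v\quad(v\in V).
\]
Let $N>0$ be even. Using disjoint cylinders, place $\psi(N)$ on $(\theta_0,t_v)$ for each $v\in V$, and place $\psi(-(2n)^7N)$ on $(\theta_0,t_u,t_v)$ for each edge $uv$ of $\mathcal G^+$. Let $Y_N$ be surgery on the resulting link. Again, $L_0$ and the twisting circles have a diagram of polynomial size $m$ independent of $N$. By Lemma~\ref{lem:gadget} we have $G=q_0+NH$, where
\[
H=\sum_{v\in V}4\min(\|\theta_0\|,\|t_v\|)-(2n)^7\sum_{uv\in\mathcal G^+}f(\theta_0,t_u,t_v).
\]
Put $\Omega=\{H>2k-1\}$ and $\delta=1/(4n)$. The next lemma says that paths in $\Omega$ are reconfiguration sequences.

\begin{lem}\label{lem:path}
If some path in $\Omega$ contains a point with $\|t_a\|>\delta$ and a point with $\|t_b\|>\delta$, then $A$ and $B$ are $k$-equivalent.
\end{lem}
\begin{proof}
For $\theta\in\Omega$, let $I(\theta)=\{v\in V:\|t_v\|>\delta\}$. Since $2k-1<H\leq2|I(\theta)|+1$, we have $|I(\theta)|\geq k$. We also have $\|\theta_0\|>\delta$, as otherwise $H\leq1$. No edge $uv$ of $\mathcal G^+$ has both $\|t_u\|>\delta$ and $\|t_v\|>\delta$. Indeed, \eqref{eq:f} would then give $(2n)^7f(\theta_0,t_u,t_v)>2n$, and so $H<0$.

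Therefore $I(\theta)$ is independent. It is contained in $A$ if $\|t_a\|>\delta$, and in $B$ if $\|t_b\|>\delta$. Finally, $I(\theta')\supset I(\theta)$ for all $\theta'$ near $\theta$, so the $k$-equivalence class of $I(\theta)$ is locally constant on $\Omega$.
\end{proof}

\begin{prop}\label{prop:gap}
Let $E_0=C_0m^2+n+7$. If $A$ and $B$ are $k$-equivalent, then $d(Y_N)\geq2kN-E_0$. Otherwise, $d(Y_N)\leq(2k-\frac12)N+E_0$.
\end{prop}
\begin{proof}
Suppose first that $A$ and $B$ are $k$-equivalent. Keep $\theta_0=\frac12$, and represent a set $I\subset V$ by $\theta_v=\frac12$ for $v\in I$ and $\theta_v=0$ otherwise. Starting from $A$ and $\theta_+=\theta_-=0$, follow the path which
\begin{enumerate}
\item increases $t_a$ by $1$, keeping $t_b$ fixed;
\item runs through a reconfiguration sequence from $A$ to $B$, changing one $\theta_v$ at a time;
\item increases $t_b$ by $2$, keeping $t_a$ fixed;
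\item runs through the sequence backwards.
\end{enumerate}
At every moment, the vertices $u$ with $t_u\notin\Z$ are independent in $\mathcal G^+$, and at least $k$ of the $\theta_v$ equal $\frac12$. So $H\geq2k$ along the path. Its net effect is to increase $\theta_+$ by $1$. Its translates therefore join up to a map from $\R$ whose $\theta_+$-coordinate is proper and of degree one. This is a spanning cycle for $\Lambda_0$, with $\Pi=\{\theta_+=0\}$. On it $-2\leq\theta_-\leq0$, so $q_0\geq-n-4$. The first inequality now follows from Proposition~\ref{prop:twist}(1).

Suppose next that $A$ and $B$ are not $k$-equivalent. We construct a hypersurface separating the two ends of the $\theta_+$-axis. Consider the open set
\[
\mathcal O=\Omega\ \cup\ \{t_a,t_b<-1\}\ \cup\ \{t_a,t_b>1\}.
\]
A path in $\mathcal O$ from the second piece to the third would contain a path in $\Omega$ on which each of $t_a$ and $t_b$ takes the value $\frac12$. This is excluded by Lemma~\ref{lem:path}. So the component $\mathcal O_-$ of $\mathcal O$ containing the second piece misses the third. The closed set
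\[
P=\{H\geq2k-\tfrac12\}\ \cup\ \{t_a,t_b\leq-2\}\ \cup\ \{t_a,t_b\geq2\}
\]
lies in $\mathcal O$, and hence $P\cap\mathcal O_-$ and $P-\mathcal O_-$ are disjoint closed sets. Choose a smooth function equal to $0$ on the first and $1$ on the second. Let $Z$ be the preimage of a regular value in $(0,1)$. This is a properly embedded hypersurface disjoint from $P$.

Where $\theta_-$ is bounded, $\theta_+$ is bounded on the complement of $P$. Thus projection along the $\theta_+$-axis is proper on $Z$. Every line parallel to this axis has one end in $P\cap\mathcal O_-$ and the other in $P-\mathcal O_-$, so the projection has odd degree. Since $-\Lambda_0$ is negative definite on the axis, $Z$ is a spanning cycle for $-\Lambda_0$.

It remains to bound $q_0$ on $Z$. Put $x=t_a+\frac12$ and $y=t_b+\frac32$. Then
\[
q_0\leq x^2-(y-2x)^2=-3x^2+4xy-y^2.
\]
The right side is at most $x^2$, is at most $y^2/3$, and is nonpositive if $xy\leq0$. Outside $P$, either $|t_a|<2$, or $|t_b|<2$, or $xy<0$. In each case $q_0\leq7$. Hence $G\leq(2k-\frac12)N+7$ on $Z$, and Proposition~\ref{prop:twist}(2) gives the second inequality.
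\end{proof}

\section{Surgeries on knots}\label{sec:knots}
In Section~\ref{sec:reconfiguration}, the component with coordinate $\theta_0$ passes through every cylinder. This allows us to replace the link by a knot.

\begin{lem}\label{lem:knot}
There is a knot $K\subset S^3$ with $Y_N=S^3_{-1}(K)$. A diagram of $K$ can be computed in time polynomial in $n$ and $N$.
\end{lem}
\begin{proof}
Let $K_0$ be the component with coordinate $\theta_0$. Before the braids are inserted, the components of $L_0$ bound disjoint disks, each consisting of a round disk with thin strips along the fingers. In every cylinder, the first hole contains a single strand, and it belongs to $K_0$. The inserted braid has zero framings and becomes trivial when this strand is deleted. It is therefore obtained from the trivial braid by dragging the first strand along a loop in the complement of the other holes.

After an isotopy inside the cylinders, then, all components other than $K_0$ are in their original positions. They bound disjoint disks and have framings $\pm1$. Blowing them down turns $K_0$ into a knot $K\subset S^3$. Its framing is still $-1$, because all linking numbers vanish.

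To draw $K$, consider the Artin action of a braid $\psi(e)$ on the free group with standard generators $x_1,\dots,x_{2r}$, where $|e|\leq(2n)^7N$. Each factor $\Delta_S^{\pm e}$ sends the generators to words of length $O(|e|)$, and there are at most $64$ factors. So the image $\lambda x_1\lambda^{-1}$ of $x_1$ has polynomial length and can be computed in polynomial time. The loop above is obtained by deleting the letters $x_1^{\pm1}$ from $\lambda$. We can therefore draw $K_0$ as a polygon with polynomially many edges, meeting the disks in polynomially many points. Slide these points along the strips into the round disks, insert one full twist in the strands through each round disk, and project. Each of these three steps increases the size polynomially.
\end{proof}

\mainthm*

\begin{proof}
Given an instance of the problem in Theorem~\ref{thm:reconfiguration}, take $N=8E_0$ and $R=2kN-E_0$. This is not circular, since $E_0$ does not depend on $N$, and $N$ is polynomial in $n$. Construct $K$ by Lemma~\ref{lem:knot}. By Proposition~\ref{prop:gap}, $d(S^3_{-1}(K))\geq R$ if $A$ and $B$ are $k$-equivalent, and $d(S^3_{-1}(K))\leq R-2E_0$ otherwise. Hence the problem is $\PSPACE$-hard.

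For membership it suffices to compute $V_0(\overline K)$ in polynomial space. Convert the diagram into a grid diagram for $\overline K$ of polynomial size. By \cite{MOS}, its filtered grid complex $GC^-$ is filtered homotopy equivalent to the knot Floer complex. Let $\mathcal F\subset GC^-$ be the subcomplex of Alexander filtration at most zero. Then $V_0(\overline K)$ is the least $j\geq0$ for which $H_{-2j}(\mathcal F)\to H_{-2j}(GC^-)$ is nonzero, and it is at most the number of crossings. This map is nonzero exactly when
\[
\dim\ker\big(\partial|_{\mathcal F_{-2j}}\big)>\operatorname{rank}\big(GC^-_{1-2j}\xrightarrow{\partial}GC^-_{-2j}\big)-\operatorname{rank}\big(GC^-_{1-2j}\xrightarrow{\partial}(GC^-/\mathcal F)_{-2j}\big).
\]
In these degrees, a basis element consists of a permutation and a monomial of polynomially bounded degree. It is thus a string of polynomial length, and its gradings and the matrix entries of $\partial$ can be computed in polynomial time. The rank of a $T\times T$ matrix over $\F$ can be computed in space $O(\log^2T)$ \cite{Mulmuley,Borodin}. Here $\log T$ is polynomial. Recomputing entries whenever they are needed, we obtain an algorithm which runs in polynomial space.
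\end{proof}

\end{document}
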